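\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ran}{ran}

\title{The Local MANOVA Law and Tracy--Widom Fluctuations\\ for Random Subsets of Deterministic Frames}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
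We consider a uniformly random subset, of proportional size, of a deterministic tight frame of $N$ vectors. Under explicit incoherence conditions, we prove that the eigenvalues of its Gram matrix obey Wachter's MANOVA law down to optimal scales. We also prove that at each soft edge they fluctuate on the scale $N^{-2/3}$ according to the Tracy--Widom law, with the centring and scaling of the Jacobi ensemble. This establishes, for the extremal eigenvalues, the universality observed by Haikin, Zamir, and Gavish. The results cover every real equiangular tight frame with aspect ratio bounded away from $0$ and $1$, random induced subgraphs of Paley graphs, and random submatrices of the Fourier and Walsh--Hadamard matrices.

The main tool is an operator norm estimate on the entrywise square of a resolvent, which we propagate while deleting the frame vectors one at a time.
\end{abstract}

\section{Introduction}

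A tight frame is a family of vectors $f_1,\dots,f_N\in\C^r$ with $\sum_j f_jf_j^*=1$. Its Gram matrix $P$ is an orthogonal projection of rank $r$. In compressed sensing, erasure coding, and randomized linear algebra, one retains a random subset $S$ of the vectors. The conditioning of what remains is determined by the extremal eigenvalues of the principal submatrix $P_S$. We study the regime where $r$ and $|S|$ are proportional to $N$.

If the range of $P$ is Haar distributed, then $P_S$ belongs to the Jacobi, or MANOVA, ensemble. Its limiting spectrum was found by Wachter \cite{W}, and its edge statistics are of Tracy--Widom type by the work of Collins \cite{C} and Johnstone \cite{J}. The edge results rest on the explicit joint density of the eigenvalues.

Frames used in practice are deterministic, so that $P_S$ depends on at most $N$ random bits. Farrell \cite{F} showed that Wachter's law nevertheless describes random submatrices of the Fourier matrix. Haikin, Zamir, and Gavish \cite{HZG} then found numerically that subsets of many deterministic frames cannot be told apart from the Jacobi ensemble, even by their rates of convergence or their extremal eigenvalues. They conjectured that this is a universal phenomenon. Convergence of the empirical spectral measure was proved by Magsino, Mixon, and Parshall \cite{MMP} for frames of Paley type, and by Kunisky \cite{Ku} in general. For the largest eigenvalue, \cite{Ku} gives a sufficient condition for convergence to the edge and verifies it for unitarily invariant models. The norm estimates of \cite{T1} hold for general frames but do not identify the edge. We know of no earlier optimal local law or edge fluctuation result for a deterministic frame in this regime.

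Our hypotheses on the frame are, informally, as follows.
\begin{itemize}
\item[(A1)] The entries of $P-r/N$ are of size $N^{-1/2}$.
\item[(A2)] The squared moduli of these entries, and likewise their squares, form a matrix close in operator norm to one with constant entries.
\end{itemize}
Both are automatic for real equiangular tight frames. We prove the following.
\begin{itemize}
\item[(R1)] The resolvent of $P_S$ satisfies a local law with optimal error bounds (Theorem \ref{thm:local}).
\item[(R2)] There are no outliers, and the extremal eigenvalues converge jointly to the Airy process (Theorem \ref{thm:edge}).
\end{itemize}

Our argument resembles the work of Knowles and Yin \cite{KY} on the isotropic semicircle law in two respects. The first is that quadratic forms of a resolvent in deterministic directions can be bounded with high probability by changing one random variable at a time and closing a Gr\"onwall inequality. The second is that such bounds locate extremal eigenvalues, through the zeros of a determinant. Here the directions are the frame vectors, and each elementary change is the rank-one deformation that deletes one of them. In \cite{KY} the changes are small and lead to a Gaussian matrix. In our setting they are of order one and there is no Gaussian matrix to compare with. A new estimate is therefore needed to close the inequality.

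\subsection{Outline and sketch of proofs}

Section \ref{sec:results} contains the results and examples. In Section \ref{sec:local} we rewrite the resolvent in terms of a matrix $Y$, all of whose entries should be small. As indices are deleted, $Y$ is close to a martingale. The quadratic variation of $Y_{xy}$ involves $\sum_l|Y_{xl}|^2|Y_{ly}|^2$, and estimating one factor by its maximum gains nothing. We proceed in three steps.
\begin{enumerate}
\item A matrix martingale inequality shows that $(|Y_{xy}|^2)$ is close in operator norm to a matrix with constant entries.
\item This gives sharp bounds on the $\ell^4$-norms of the rows of $Y$.
\item These in turn give sharp bounds on the entries.
\end{enumerate}
Following a resolvent along characteristics is a known method; see \cite{SW,AH}, and \cite{HK} for a flow of Bernoulli variables. Equations for $|Y_{xy}|^2$ are central to the theory of band matrices \cite{EKYY,YY}. Matrix concentration was applied to diagonal disorder in \cite{BDH}.

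In Section \ref{sec:out} we exclude outliers by counting the zeros of a determinant. In Section \ref{sec:edge} we derive the microscopic loop equations at the edge, using discrete integration by parts in the spirit of \cite{BHKY}. The main point is that the variance of the diagonal entries of $Y$ is the same as if the eigenvectors were Gaussian. The characterization of the Airy process by Bourgade and Huang \cite{BH} then identifies the limit. Apart from standard matrix inequalities, that theorem and Tropp's inequality \cite{T2} are the only external results used in the proofs of our theorems.

\section{Results}\label{sec:results}

\subsection{The setup}

Fix $c_0>0$. Let $P$ be a deterministic $N\times N$ orthogonal projection of rank $r$, and let $S$ be a uniformly random $k$-element subset of $\{1,\dots,N\}$. We assume that $\gamma:=r/N$ and $p:=k/N$ lie in $[c_0,1-c_0]$. The eigenvalues of $P_S=(P_{ij})_{i,j\in S}$ are $\lambda_1\ge\dots\ge\lambda_k$.

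An event has \emph{overwhelming probability} if its complement has probability $O(N^{-D})$ for every $D$. We write $A\prec B$ if, for every $\nu>0$, we have $|A|\le N^\nu B$ with overwhelming probability. We use this for deterministic quantities too. We write $A\lesssim B$ for $A\le CB$.

The entrywise product of matrices is denoted by $\circ$, and $\avg A:=N^{-1}\tr A$. The matrix with all entries $1/N$ is $J$. The projection onto the $l$-th coordinate is $E_l$. Set
\[
K:=\frac{P-\gamma}{\sqrt{\gamma(1-\gamma)}}.
\]

\begin{assumption}\label{ass}
We have
\[
\max_{i,j}|K_{ij}|\prec N^{-1/2},\qquad \|K\circ\overline K-J\|\prec N^{-1/2}.
\]
Moreover, one of the following holds.
\begin{itemize}
\item[(i)] $K$ is real. We then set $\beta:=1$ and $\theta:=1$.
\item[(ii)] $\|K\circ K-\theta J\|\prec N^{-1/2}$ for some $\theta\in[-1,1-c_0]$. We then set $\beta:=2$.
\end{itemize}
\end{assumption}

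This assumption is in force throughout. We introduce the constants
\[
q:=\sqrt{p(1-p)},\quad \xi_+:=\frac qp,\quad \xi_-:=-\frac pq,\quad
\kappa_1:=\frac{1-2\gamma}{\sqrt{\gamma(1-\gamma)}},\quad \kappa_2:=\frac{1-2p}{q},
\]
\[
v:=q\sqrt{\gamma(1-\gamma)},\qquad \lambda_0:=\gamma+p-2\gamma p,\qquad \lambda_\pm:=\lambda_0\pm2v.
\]
Wachter's law has a density on $[\lambda_-,\lambda_+]$, and possibly atoms at $0$ and $1$.

\subsection{The local MANOVA law}

For $z\in\C\setminus\R$, let $a$ be the solution of $a+a^{-1}=z$ with $|a|<1$. Define
\[
\chi_\xi(a):=\frac a{\xi^2}-\frac{\kappa_1}\xi-\frac1a,\qquad m(z):=\frac1{\chi_{\xi_+}(a)},\qquad \Lambda(a):=\frac1{\sqrt{N(1-|a|^2)}}.
\]
The function $m$ is the Stieltjes transform of Wachter's law in the variable $(\lambda-\lambda_0)/v$. The corresponding resolvent is $G_S(z):=((P_S-\lambda_0)/v-z)^{-1}$.

\begin{theorem}[Local MANOVA law]\label{thm:local}
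Fix $\delta>0$. Uniformly in $|z|\le\delta^{-1}$ satisfying $\Lambda(a)\le N^{-\delta}|\im a|$, we have
\[
\max_{i,j\in S}\bigl|(G_S)_{ij}-\delta_{ij}m\bigr|\prec|m|\Lambda,\qquad
\Bigl|\frac1k\tr G_S-m\Bigr|\prec\frac{|m|}{N|\im z|}.
\]
\end{theorem}

In the bulk the condition on $z$ holds for $|\im z|\ge N^{-1+3\delta}$. At the edges it holds for $|\im z|\ge N^{-2/3+2\delta}$. Thus in both cases the theorem reaches the scale of the eigenvalue spacing, up to an arbitrarily small power of $N$.

\subsection{The extremal eigenvalues}

Let
\[
\mu:=\kappa_1+\kappa_2,\qquad \alpha:=(\mu^2/N)^{1/3},\qquad d:=\max\{k+r-N,0\}.
\]
We have $\mu=0$ exactly when $p+\gamma=1$, in which case $\lambda_+=1$ is a hard edge. By counting dimensions, $P_S$ always has at least $d$ eigenvalues equal to $1$. We normalize the $\mathrm{Airy}_\beta$ point process to have density asymptotic to $\sqrt{|x|}/\pi$ at $-\infty$. Its top point has the Tracy--Widom law $\mathrm{TW}_\beta$.

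\begin{theorem}[Extremal eigenvalues]\label{thm:edge}
Suppose that $|p+\gamma-1|\ge c_0$.
\begin{itemize}
\item[(i)] For every $\delta>0$ we have $\lambda_{d+1}\le\lambda_++N^{-2/3+\delta}$ with overwhelming probability.
\item[(ii)] For every fixed $n$, the vector $\bigl((\lambda_{d+j}-\lambda_+)/(v\alpha^2)\bigr)_{j=1}^n$ converges in distribution to the $n$ largest points of the $\mathrm{Airy}_\beta$ process.
\end{itemize}
\end{theorem}

\begin{remark}
Assumption \ref{ass} is invariant under $P\mapsto1-P$. Hence the analogous statement holds at $\lambda_-$ if $|p-\gamma|\ge c_0$. To leading order, the centring and scaling are those found in \cite{J} for the Jacobi ensemble. We do not treat hard edges or microscopic statistics in the bulk.
\end{remark}

\begin{remark}[Equiangular tight frames]
For such a frame $K_{ii}=0$ and $|K_{ij}|^2=1/(N-1)$ for $i\neq j$. Hence $\|K\circ\overline K-J\|=1/(N-1)$, and every real equiangular tight frame satisfies Assumption \ref{ass} with $\beta=1$.

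For a complex example, let $N\equiv3\pmod 4$ be prime and take the rows of the Fourier matrix indexed by the quadratic residues. The Gauss sum gives $K_{ij}^2=-N^{-1}+O(N^{-3/2})$ for $i\ne j$. The assumption then holds with $\beta=2$ and $\theta=-1$.
\end{remark}

\begin{remark}[Paley graphs]
Let $M\equiv1\pmod4$ be prime and $N=M+1$. Take $K$ to be $M^{-1/2}$ times the Paley conference matrix, which is indexed by $\mathbb F_M\cup\{\infty\}$. This matrix is invariant under a transitive group of signed permutations. Hence conditioning on $\infty\notin S$ does not change the law of the spectrum of $P_S$.

It follows that, for $c_0\le p\le1/2-c_0$, the $\pm1$ adjacency matrix of a random $k$-vertex induced subgraph of the Paley graph has largest eigenvalue $q\sqrt M\,(2+\alpha^2\zeta_N)$, where $\zeta_N$ converges in law to $\mathrm{TW}_1$.
\end{remark}

\begin{remark}[Fourier and Hadamard matrices]
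Take $r$ uniformly random rows of the unitary Fourier matrix of $\mathbb Z_N$ or of $\mathbb Z_2^n$. Let $(\eta_\omega)$ be the indicator of this set of rows, normalized by $\sum\eta_\omega=0$ and $\sum\eta_\omega^2=N$. The entries of $K$ are the Fourier coefficients of $\eta$. The matrices $K\circ\overline K$ and $K\circ K$ are convolutions, with eigenvalues $N^{-1}\sum_\omega\eta_\omega\eta_{\omega+h}$ and $N^{-1}\sum_\omega\eta_\omega\eta_{h-\omega}$ respectively.

All these quantities change by $O(1/N)$ under a transposition of two values of $\eta$. By Azuma's inequality, Assumption \ref{ass} holds with overwhelming probability, with $\theta=0$ for $\mathbb Z_N$ and with $\beta=1$ for $\mathbb Z_2^n$. Theorem \ref{thm:edge} therefore applies to the squared singular values of a uniformly random $r\times k$ submatrix. The limit is $\mathrm{TW}_2$ for the Fourier matrix and $\mathrm{TW}_1$ for the Walsh--Hadamard matrix.
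\end{remark}

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

\subsection{Preliminaries}

Let $Q$ be the coordinate projection onto $S$, and let $\Xi:=(Q-p)/q=\diag(\xi_l)$. Thus $\xi_l=\xi_+$ for $l\in S$ and $\xi_l=\xi_-$ otherwise. We have
\[
K^2=1+\kappa_1K,\qquad \Xi^2=1+\kappa_2\Xi,\qquad \tr K=\tr\Xi=0.
\]
In particular $K^{-1}=K-\kappa_1$ and $\Xi^{-1}=\Xi-\kappa_2$. Define
\[
Y(a):=(K^{-1}-a\Xi)^{-1},\qquad X:=\Xi K+K^{-1}\Xi^{-1}=\frac{1-\lambda_0-(P-Q)^2}{v}.
\]
As is familiar from the theory of two projections, $X$ is Hermitian and commutes with $K$ and $\Xi$. Its restriction to $\C^S$ is $(P_S-\lambda_0)/v$. We write $G(z):=(X-z)^{-1}$.

\begin{lemma}[Algebraic identities]
For $z=a+a^{-1}$ we have
\begin{gather}
(K^{-1}-a\Xi)(K-a\Xi^{-1})=a(z-X),\qquad Y=(\Xi^{-1}-K/a)G,\label{factor}\\
a(\xi+\xi^{-1})Y_{ij}=-\delta_{ij}+\chi_\xi(a)G_{ij}\qquad\text{if }\xi_i=\xi_j=\xi,\label{block}\\
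(1-a^2)\avg Y=a(\kappa_1+a\kappa_2)\avg{\Xi Y}.\label{trace}
\end{gather}
Moreover, let $D$ be Hermitian with $D^2=s+\sigma D$ for real $s,\sigma$. Then $Y=(K^{-1}-tD)^{-1}$ and $Y'=(K^{-1}-t'D)^{-1}$ satisfy
\begin{equation}\label{ward}
\begin{gathered}
(1-stt')YY'=1+tYD+(\kappa_1+t'D)Y'+t(\kappa_1+\sigma t')YDY',\\
Y-Y'=(t-t')YDY'.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Multiplying out gives \eqref{factor}. On the coordinates where $\Xi=\xi$, the compression of $K$ equals $(X+\kappa_1/\xi)/(\xi+\xi^{-1})$. Inserting this into \eqref{factor} gives \eqref{block}.

For the first identity of \eqref{ward}, insert $YK=1+Y(\kappa_1+tD)$ and $KY'=1+(\kappa_1+t'D)Y'$ into $(YK)(KY')=YY'+\kappa_1YKY'$. The second is the resolvent identity.

Finally, comparing $\tr K(KY)$ with $\tr(1+\kappa_1K)Y$ gives $\tr Y=a\tr\Xi YK$. Substituting for $YK$ yields \eqref{trace}.
\end{proof}

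Let $\|A\|_\square$ be the largest Euclidean norm of a row or column of $A$. The Schur test and the factorization bound for Schur multipliers give
\begin{equation}\label{schur}
\|A\circ B\|\le\|A\|_\square\|B\|_\square,\qquad \|B\circ(AMA')\|\le\|B\|\,\|M\|\,\|A\|_\square\|A'\|_\square.
\end{equation}

We use the matrix Freedman inequality \cite[Corollary 1.3]{T2} in the following form. We write $\E_n$ for conditional expectation at time $n$, and $\Delta$ for the increment from $n$ to $n+1$.

\begin{lemma}\label{freedman}
Let $(M_j)$ be a matrix martingale with $M_0=0$, with at most $N$ rows and columns, and with $\|\Delta M_j\|\le R$ for $j<n$. Let $\sigma>0$ be deterministic. With overwhelming probability, if both $\sum_{j<n}\E_j\Delta M_j\Delta M_j^*$ and $\sum_{j<n}\E_j\Delta M_j^*\Delta M_j$ have norm at most $\sigma^2$, then $\|M_n\|\le(\sigma+R)(\log N)^2$.
\end{lemma}

By the \emph{variance} of a step we mean the larger of the norms of the two summands. In view of \eqref{block}, Theorem \ref{thm:local} follows from the next result.

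\begin{proposition}\label{prop:Y}
Fix $\delta>0$. Uniformly in $|a|<1$ with $\Lambda(a)\le N^{-\delta}|\im a|$, we have
\[
\max_{i,j}|Y_{ij}|\prec\Lambda,\qquad \frac1k\sum_{i\in S}Y_{ii}\prec\frac{\Lambda^2}{|\im a|},\qquad
\|K\circ(Y-K)\|+\|K\circ(Y-K)^\top\|\prec\Lambda.
\]
\end{proposition}

The proof occupies the remainder of this section.

\subsection{Deleting one index}

Delete indices in uniformly random order, to obtain $\{1,\dots,N\}=S_0\supset S_1\supset\dots\supset S_{N-k}=S$. Let $Q_n$ be the projection onto $S_n$. Put $k_n:=N-n$, $s_n:=n/k_n$, $t:=a/\xi_+$, and
\[
D_n:=s_nQ_n-(1-Q_n),\qquad Y_n:=(K^{-1}-tD_n)^{-1}.
\]
Then $Y_0=K$, $Y_{N-k}=Y(a)$, and $D_n^2=s_n+(s_n-1)D_n$. Define
\[
\eps_n:=1-|t|^2s_n,\qquad \Lambda_n:=(N\eps_n)^{-1/2},\qquad \omega_n:=\Lambda_n/|\im a|.
\]
The sequence $\eps_n$ decreases from $1$ to $1-|a|^2$, and $\Lambda_n\le\omega_n\le N^{-\delta}$. Since $\eps_n-\eps_{n+1}=|t|^2N/(k_n(k_n-1))$, we have
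\begin{equation}\label{sums}
\frac1N\sum_{j<n}\eps_j^{-1}\lesssim\log N,\qquad \frac1N\sum_{j<n}\eps_j^{-1-u}\lesssim\eps_n^{-u}\quad(u>0\text{ fixed}).
\end{equation}
All sums over steps below are evaluated using \eqref{sums}.

The inverse defining $Y_n$ exists. Indeed, $(K^{-1}-tD_n)u=0$ implies $u^*D_nu=0$, because $t\notin\R$. The identity $\|Ku\|^2=\|u\|^2+\kappa_1u^*Ku$ then gives $\eps_n\|u\|^2=0$.

Fix $0<\nu\le\delta/10$ and set $\psi:=N^\nu$. Let $\tau$ be the first $n$ at which $\max_{i,j}|(Y_n)_{ij}|>\psi\Lambda_n$. All martingales below are stopped at $\tau$. Their steps are estimated at times $n<\tau$, and we drop the index $n$ from $k_n,S_n,Q_n,Y_n,\eps_n,\Lambda_n,\omega_n$. Lemma \ref{freedman} is always combined with a union bound over times and matrix indices.

Using \eqref{ward} for the pairs $(t,\bar t)$ and $(\bar t,t)$, we get
\begin{equation}\label{basic}
(YY^*)_{ii},\ (Y^*Y)_{ii}=\frac{1+O(\psi\omega)}{\eps},\qquad \|Y\|\lesssim\frac1{\eps|\im a|}=N\Lambda\omega.
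\end{equation}

Let $l\in S$ be the next index to be deleted, and put $b:=t(1+s_{n+1})$. Then $t\,\Delta D=b(Q/k-E_l)$. Define $\wt Y:=(Y^{-1}-bQ/k)^{-1}$, which does not depend on $l$. The rank-one deformation formula gives
\[
\Delta Y=U-V_l,\qquad U:=\wt Y-Y=\frac bk\wt YQY,\qquad V_l:=\zeta_l\wt YE_l\wt Y,\qquad \zeta_l:=\frac b{1+b\wt Y_{ll}}.
\]
Since $\|Y\|/N\ll1$, a Neumann series shows that $\|\wt Y\|\lesssim\|Y\|$ and $\|\wt Y\|_\square\lesssim\eps^{-1/2}$. Hence
\begin{equation}\label{U}
|U_{ij}|\lesssim\Lambda^2,\qquad \|U\|_\square\lesssim\Lambda\omega\eps^{-1/2},\qquad |\wt Y_{ij}|\lesssim\psi\Lambda,\qquad \zeta_l=b+O(\psi\Lambda).
\end{equation}
Averaging over $l$ and using $Y=(1-bYQ/k)\wt Y$, we find that the leading terms cancel:
\begin{equation}\label{drift}
\E_n\Delta Y=\frac1k\wt Y\bigl(b^2Q\diag(Y)+R\bigr)\wt Y,\qquad \|R\|\lesssim\psi^2\Lambda\omega.
\end{equation}
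The matrix in parentheses has norm $O(\psi\Lambda)$. Therefore
\begin{equation}\label{driftrow}
\|\E_n\Delta Y\|_\square\lesssim\frac{\psi\omega}{N\eps^{3/2}},\qquad \|\E_nV_l\|_\square\lesssim\Lambda\omega\eps^{-1/2}.
\end{equation}

The next observation is the source of our gain. For any matrix $B$ not depending on $l$, we have $V_l\circ B=\zeta_l\diag(\wt Y_{\cdot l})\,B\diag(\wt Y_{l\cdot})$. Bounding the last diagonal factor by $C\psi\Lambda$ and summing over $l$, we obtain the operator inequality
\[
\E_n(V_l\circ B)(V_l\circ B)^*\le\frac{C\psi^2\Lambda^2}N\,(\wt Y\wt Y^*)\circ(BB^*).
\]
The product in the other order is treated in the same way. By \eqref{schur},
\begin{equation}\label{key}
\|V_l\circ B\|\lesssim\psi^2\Lambda^2\|B\|,\qquad \text{and $V_l\circ B$ has variance }\lesssim\frac{\psi^2\Lambda^2\|B\|^2}{N\eps}.
\end{equation}

We also need a Gr\"onwall inequality. Let $r_j:=(1+C\psi\omega_j)(\eps_j-\eps_{j+1})/\eps_j$. If $\eps_nA_n$ is nondecreasing, then
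\begin{equation}\label{gronwall}
u_n\le A_n+\sum_{j<n}r_ju_j\quad\text{for all }n\le n_0\qquad\Longrightarrow\qquad u_{n_0}\lesssim A_{n_0}\log N.
\end{equation}
This follows by iteration from $\prod_{j<i<n}(1+r_i)\lesssim\eps_j/\eps_n$ and $\sum_jr_j\lesssim\log N$.

\subsection{Estimate of the entrywise squares}

Set $T:=Y\circ\overline Y$ and $T'':=Y\circ Y^\top$. We treat both as $H=Y\circ Y^\sharp$, where $\sharp$ is conjugation or transposition. Write
\[
H=hJ+F,\qquad h:=\frac1N\sum_{i,j}H_{ij}.
\]
By \eqref{basic} we have $|h|\le(1+C\psi\omega)/\eps$. Since $|b|^2/N=(\eps_n-\eps_{n+1})k/(k-1)$, this gives
\begin{equation}\label{rate}
\bigl(1+O(N^{-1})\bigr)|b|^2|h|/N\le r_n
\end{equation}
for a suitable constant in the definition of $r_n$.

\begin{lemma}\label{lem:F}
With overwhelming probability, $\|F_n\|\le\psi^2\omega_n/\eps_n$ for all $n<\tau$.
\end{lemma}

\begin{proof}
Let $\wt H:=\wt Y\circ\wt Y^\sharp$. By \eqref{schur} and \eqref{U}, we have $\|H\|\lesssim1/\eps$ and $\|\wt H-H\|\lesssim\Lambda\omega/\eps$. Note that
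\[
\Delta H=\Delta Y\circ Y^\sharp+Y\circ\Delta Y^\sharp+(U-V_l)\circ(U-V_l)^\sharp,\qquad V_l\circ V_l^\sharp=\zeta_l\zeta_l^\sharp\wt HE_l\wt H.
\]
We estimate the conditional expectations of all terms except $V_l\circ V_l^\sharp$ using \eqref{schur}, \eqref{U}, and \eqref{driftrow}. This gives
\begin{equation}\label{riccati}
\E_n\Delta H=\frac{bb^\sharp}N HWH+O\Bigl(\frac{\psi\omega}{N\eps^2}\Bigr),\qquad W:=\frac NkQ,
\end{equation}
in operator norm.

The martingale step is the centred version of $-V_l\circ\wt Y^\sharp-\wt Y\circ V_l^\sharp+V_l\circ V_l^\sharp$. For the first two terms we use \eqref{key} and $\Lambda\|\wt Y\|\lesssim\omega/\eps$. For the third we use $\|\wt H\|_\square^2\lesssim\psi^2\Lambda^2/\eps$. The step thus has norm $O(\psi\omega/\eps)$ and variance $O(\psi^2\omega^2/(N\eps^3))$.

By Lemma \ref{freedman}, the martingale is $O(A_n)$, where $A_n:=\psi\omega_n(\log N)^2/\eps_n$. So is the sum of the errors in \eqref{riccati}. So is $F_0$, because $H_0=K\circ\overline K$.

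Let $\Pi:=1-J$. Since $JWJ=J$, we have
\[
\Pi HWH\Pi=\Pi FWF\Pi,\qquad \Pi HWHJ=h\,\Pi FJ+h\,\Pi F\Pi WJ+\Pi FWFJ,
\]
and symmetrically for $JHWH\Pi$. Put $x:=\|\Pi F\Pi\|$ and $u:=\max\{\|\Pi FJ\|,\|JF\Pi\|\}$. Then $\|F\|\le x+2u$, because $JFJ=0$. Using \eqref{rate} we find
\[
x_n\lesssim A_n+\frac1N\sum_{j<n}\|F_j\|^2,\qquad
u_n\le\sum_{j<n}r_ju_j+CA_n+\frac CN\sum_{j<n}\Bigl(\frac{x_j}{\eps_j}+\|F_j\|^2\Bigr).
\]
Suppose that the claim holds before time $n$. Then $N^{-1}\sum_{j<n}\|F_j\|^2\lesssim\psi^4\omega_n^2/\eps_n\le A_n$. Hence $x_j\lesssim A_j$ for $j\le n$, and \eqref{gronwall} gives $u_n\lesssim A_n\log N$. This proves the claim at time $n$.
\end{proof}

It follows that $\wt H=hJ+O(\psi^2\omega/\eps)$ as well.

\subsection{Estimate of the trace}

Let $\mathbf y:=(Y_{ii})_{i=1}^N$ and $g:=k^{-1}\tr QY$. Let $\mathbf 1_S$ be the indicator vector of $S$.

\begin{lemma}\label{lem:g}
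With overwhelming probability, $|g_n|\le\psi^4\Lambda_n\omega_n$ for all $n<\tau$.
\end{lemma}

\begin{proof}
We have $g_0=0$ and
\[
(k-1)\Delta g=g-Y_{ll}+\tr Q\Delta Y-(\Delta Y)_{ll}.
\]
Here $g-Y_{ll}=O(\psi\Lambda)$ has conditional mean zero, and $(\Delta Y)_{ll}=O(\psi^2\Lambda^2)$. By \eqref{drift} and Lemma \ref{lem:F},
\[
\E_n\tr Q\Delta Y=\frac{b^2}k\mathbf 1_S^\top\wt T''Q\mathbf y+O\Bigl(\frac{\psi^2\Lambda\omega}\eps\Bigr)=\frac{b^2hk}N\,g+O\Bigl(\frac{\psi^3\Lambda\omega}\eps\Bigr).
\]

The random part of $\tr Q\Delta Y$ is $-\zeta_l(\wt T''\mathbf 1_S)_l$, which is $O(1/\eps)$. By Lemma \ref{lem:F}, it differs from $-bhk/N$ by $O(\psi^2\omega/\eps)$ in root mean square over $l$. The martingale step of $g$ therefore has size $O(\psi^2\Lambda^2)$ and variance $O(\psi^4\omega^2/(N\eps)^2)$. Lemma \ref{freedman} and \eqref{rate} give
\[
|g_n|\le C\psi^3\Lambda_n\omega_n+\sum_{j<n}r_j|g_j|.
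\]
Since $\eps_n\Lambda_n\omega_n$ is constant, \eqref{gronwall} applies.
\end{proof}

\subsection{Estimate of the entries}

Set $L:=\psi^{1/10}$ and $\Gamma:=\Lambda\eps^{-1/2}=N^{-1/2}\eps^{-1}$. In each of the next three estimates, every factor $\psi$ comes with a factor $\omega$ or $\Lambda$, and is absorbed using $\psi^4\omega\le1$. The initial values are covered by Assumption \ref{ass}. All conclusions hold with overwhelming probability for $n\le\tau$.

\medskip\noindent\emph{The rows of $T$.}
Let $\mathbf f$ be the $x$-th row of $\wt T$. Its entries sum to $O(1/\eps)$, and $\|\mathbf f\|\lesssim\psi\Gamma$. By Lemma \ref{lem:F}, the $x$-th row of $\E_nV_l\circ\overline V_l$ has norm
\[
\lesssim\frac1N\Bigl(\frac1{\sqrt N\eps^2}+\frac{\psi^3\omega\Gamma}\eps\Bigr)\lesssim\frac\Gamma{N\eps}.
\]
By \eqref{U} and \eqref{driftrow}, the $x$-th rows of the other terms of $\E_n\Delta T$ obey the same bound. The martingale step of this row has norm $O(\psi^2\Lambda\Gamma)$ and variance
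\[
\lesssim\frac1N\Bigl(\mathbf f\,\wt T\,\mathbf f^\top+\frac{\psi^4\Lambda^4}{\eps^2}\Bigr)\lesssim\frac1N\Bigl(\frac1{N\eps^3}+\frac{\psi^4\omega\Gamma^2}\eps\Bigr)\lesssim\frac{\Gamma^2}{N\eps}.
\]
Columns are treated identically. Hence
\begin{equation}\label{rows}
\|T\|_\square\le L\Gamma.
\end{equation}
For $n<\tau$ we also get $\|\wt T\|_\square+\|\wt T''\|_\square\lesssim L\Gamma$, by \eqref{U} and Cauchy--Schwarz.

\medskip\noindent\emph{The diagonal of $Y$.}
By \eqref{drift} and Lemmas \ref{lem:F} and \ref{lem:g},
\[
\|\E_n\Delta\mathbf y\|\lesssim\frac{\|\wt T''Q\mathbf y\|}N+\frac{\psi^2\Lambda\omega}{\sqrt N\eps}\lesssim\frac{|g|+\psi^3\Lambda\omega}{\sqrt N\eps}\lesssim\frac1{N\eps^{3/2}}.
\]
The martingale step is the centred $l$-th column of $-\zeta_l\wt T''$. It has norm $O(\psi\Gamma)$ and, by \eqref{rows}, variance $O(L^2\Gamma^2)$. Hence
\begin{equation}\label{diag}
\|\mathbf y\|\le L^2\eps^{-1/2}.
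\end{equation}

\medskip\noindent\emph{A single entry.}
By \eqref{rows} we have $\sum_l|\wt Y_{il}\wt Y_{lj}|^2\lesssim L^2\Gamma^2$. The martingale step of $Y_{ij}$ thus has size $O(\psi^2\Lambda^2)$ and variance $O(L^2\Gamma^2/N)$. By \eqref{drift} and \eqref{diag},
\[
|\E_n\Delta Y_{ij}|\lesssim\frac1N\Bigl(L\Gamma\|\mathbf y\|+\frac{\psi^2\Lambda\omega}\eps\Bigr)\lesssim\frac{L^3\Lambda}{N\eps}.
\]
We conclude that $|(Y_n)_{ij}|\le L^4\Lambda_n<\psi\Lambda_n$ for all $n\le\tau$. So with overwhelming probability the process is never stopped.

\medskip
Finally, let $B\in\{K,K^\top\}$. By \eqref{schur} and \eqref{drift}, the drift of $B\circ Y$ has norm $O(\psi\Lambda/(N\eps))$. Its martingale step is controlled by \eqref{key}. Hence $\|B\circ(Y-K)\|\le\psi^2\Lambda$. Since $\nu$ was arbitrarily small, Proposition \ref{prop:Y} follows. \qed

\section{Absence of outliers: proof of Theorem \ref{thm:edge}(i)}\label{sec:out}

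From now on $S$ again has $k=pN$ elements, and $|\mu|\gtrsim1$. Choose $i\in S$ and $j\notin S$ uniformly, and let $S'$ be obtained by exchanging them. The map $(S,i,j)\mapsto(S',j,i)$ preserves the law. Hence for any functions $f_l(S)$,
\begin{equation}\label{switch}
\E\sum_l\xi_lf_l=Nq\,\E\bigl[f_j(S')-f_j(S)\bigr]=Nq\,\E\bigl[f_i(S)-f_i(S')\bigr].
\end{equation}

\begin{proposition}\label{prop:zeros}
Fix $0<\delta<1/3$. With overwhelming probability, the polynomial $\det(K^{-1}-a\Xi)$ has no zero in $[0,1-N^{-1/3+\delta}]$.
\end{proposition}

\begin{proof}
Fix $x$ in this interval. Put $\eps:=1-x$, $\Lambda:=(N\eps)^{-1/2}$, and $\eta:=N^{\delta/2}\Lambda$. Then $\Lambda/\eps\le N^{-3\delta/2}$ and $\eta/\eps\le N^{-\delta}$. Let $a=x\pm\mathrm iu\eta$ with $u\ge1$ fixed, so that Proposition \ref{prop:Y} applies. We first show that $Z:=\avg{\Xi Y}$ satisfies
\begin{equation}\label{Z}
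Z\prec\Lambda^{3/2}\eps^{1/2}.
\end{equation}

Passing from $S$ to $S'$ is a rank-two deformation. It changes each entry of $Y$, as well as $\avg Y$ and $Z$, by an amount $\prec\Lambda^2$. Let $h$ be either $Z$ or $\avg Y$, and apply \eqref{switch} to $f_l=Y_{ll}h^{n-1}\bar h^n$. For any $\nu,D>0$ we get
\[
|\E Zh^{n-1}\bar h^n|\lesssim N^\nu\,\E\Bigl[\Lambda^2(|h|+N^\nu\Lambda^2)^{2n-1}+\Lambda^3(|h|+N^\nu\Lambda^2)^{2n-2}\Bigr]+N^{-D}.
\]
Here and below, exceptional events are negligible because \eqref{factor} bounds $\|Y\|$ by a power of $N$.

For $h=Z$, the inequalities of Young and Markov give $Z\prec\Lambda^{3/2}$. This is \eqref{Z} when $\eps\gtrsim1$. For $h=\avg Y$ we use \eqref{trace} and obtain
\[
\avg Y\prec\Lambda^2/\eps+\Lambda^{3/2}\eps^{-1/2}\lesssim\Lambda^{3/2}\eps^{-1/2}.
\]
If $\eps$ is below a small constant, then \eqref{trace} and $|\mu|\gtrsim1$ give $|Z|\lesssim\eps|\avg Y|$. This proves \eqref{Z}.

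Let $a_1,\dots,a_N$ be the zeros of the determinant, so that $NZ(a)=\sum_i(a_i-a)^{-1}$. By \eqref{factor}, each $a_i+a_i^{-1}$ is real. Hence each $a_i$ is real or has modulus one. For a large fixed integer $U$ define
\[
\varphi(y):=\prod_{u=1}^U\frac{\eta^2}{y^2+u^2\eta^2}.
\]
Decomposing $\varphi$ into partial fractions and using \eqref{Z}, we find
\[
\sum_i\varphi(a_i-x)\prec N\eta\,\Lambda^{3/2}\eps^{1/2}=N^{\delta/2}(\Lambda/\eps)^{1/2}\le N^{-\delta/4}.
\]
The nonreal zeros contribute $O(N(\eta/\eps)^{2U})=o(1)$. Each real zero contributes a positive amount, which is at least a constant if the zero lies within $\eta$ of $x$. So there is no such zero. A union bound over a grid of values of $x$ concludes the proof.
\end{proof}

We now deduce Theorem \ref{thm:edge}(i). The only positive zero of $\chi_{\xi_+}$ is $a_*:=\xi_+\sqrt{(1-\gamma)/\gamma}$, and it corresponds to $\lambda=1$. By \eqref{block}, any eigenvalue of $P_S$ in $(\lambda_+,1)$ therefore gives a pole of $Y$ in $(0,1)$. Since $z-2=(1-a)^2/a$, Proposition \ref{prop:zeros} with $\delta/3$ excludes eigenvalues in $(\lambda_++N^{-2/3+\delta},1)$.

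It remains to find the multiplicity of the eigenvalue $1$, which is $\dim(\ran P\cap\C^S)$. We have
\[
\dim(\ran P\cap\C^S)-\dim(\ker P\cap\C^{S^c})=k+r-N.
\]
A nonzero vector in the first space gives a zero of the determinant at $1/a_*$. A nonzero vector in the second gives a zero at $a_*$. One of these two points lies in the interval of Proposition \ref{prop:zeros}, so one of the two spaces is trivial. The multiplicity is therefore $d$. \qed

\section{Distribution of the extremal eigenvalues: proof of Theorem \ref{thm:edge}(ii)}\label{sec:edge}

\subsection{Reduction to the loop equations}

Let $x_j:=(\lambda_j-\lambda_+)/(v\alpha^2)$, and write $z=2+\alpha^2w$. Define
\[
s(w):=\sum_{j=1}^k\frac1{x_j-w}-\frac{\alpha^2k}{\chi_{\xi_+}(1)}=\alpha^2\tr G_S(z)-\frac{\alpha^2k}{\chi_{\xi_+}(1)}.
\]
For $w_1,\dots,w_n\in\C\setminus\R$ let
\begin{multline*}
\mathcal L_n:=\E\Bigl[\Bigl(s(w_1)^2-w_1+\Bigl(\frac2\beta-1\Bigr)s'(w_1)\Bigr)\prod_{j=2}^ns(w_j)\Bigr]\\
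+\frac2\beta\sum_{j=2}^n\E\Bigl[\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}\prod_{i\ne1,j}s(w_i)\Bigr].
\end{multline*}
Difference quotients are extended holomorphically to the diagonal. We use the following special case of \cite[Theorem 1.12]{BH}.

\begin{theorem}[Bourgade--Huang]\label{thm:BH}
Let $\beta\in\{1,2\}$. For each $N$, let $s$ be a deterministic real constant plus $\sum_j(x_j-w)^{-1}$, for at most $N$ random real points $x_j$. Suppose that, for every $n\ge1$, $\mathcal L_n\to0$ uniformly on compact subsets of $(\C\setminus\R)^n$. Then $\sum_j\delta_{x_j}$ converges in distribution, in the vague topology, to the $\mathrm{Airy}_\beta$ process.
\end{theorem}

Throughout this section $\delta:=1/100$ and $\rho:=N^{\delta_1}$, where $0<\delta_1\le\delta$. We work on the domain
\[
\mathbf W:=\{w:|w|\le\rho,\ |\im w|\ge1/\rho\}.
\]
The notation $O_*(B)$ denotes a quantity $\prec\rho^CB$, where $C$ may depend on $n$ but not on $\delta_1$. Our pointwise bounds hold simultaneously on $\mathbf W$, and remain valid when $\rho$ is multiplied by a constant. By Cauchy's estimate, bounds on holomorphic quantities may therefore be differentiated in $w$.

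\begin{proposition}\label{prop:loop}
Uniformly in $w_1,\dots,w_n\in\mathbf W$ we have $\mathcal L_n=O_*(N^{-\delta/2})$.
\end{proposition}

The next four subsections prove this proposition.

\subsection{A priori bounds at the edge}

For $w\in\mathbf W$ we have
\begin{equation}\label{ascale}
1-a=O_*(N^{-1/3}),\qquad \frac1{1-|a|}=O_*(N^{1/3}),\qquad \partial_a=-\frac{1-a^2}{a^2\alpha^2}\,\partial_w.
\end{equation}
Let $Y$ and $\wh Y$ correspond to $w,\wh w\in\mathbf W$. Let $Y'$ correspond to the mesoscopic point $w':=\mathrm iN^{2\delta}$. The differences
\[
A:=Y-Y',\qquad \wh A:=\wh Y-Y'
\]
isolate the eigenvalues nearest to the edge. They have small trace norm, which we denote by $\|\cdot\|_1$.

\begin{lemma}\label{lem:micro}
We have
\begin{equation}\label{micro}
Y_{ij}=O_*(N^{-1/3}),\qquad \|K\circ Y^\top-J\|+\|K\circ Y-\theta J\|=O_*(N^{-1/3}).
\end{equation}
The same holds for $Y'$, and in addition $Y'_{ij}\prec N^{-1/3-\delta/2}$. Moreover,
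\begin{equation}\label{tracenorm}
\|A\|_1=O_*(N^{2/3+2\delta}),\qquad \|A\circ\wh A\|_1+\|A^\top\circ\wh A\|_1=O_*(N^{1/3+4\delta}).
\end{equation}
\end{lemma}

\begin{proof}
At $z=2+\mathrm i\eta$ with $\eta$ small, both $1-|a|$ and $|\im a|$ are of order $\sqrt\eta$. Proposition \ref{prop:Y} thus applies for $\eta\ge N^{-2/3+\nu}$, for any $\nu>0$. Together with Assumption \ref{ass}, it gives the claims on $Y'$.

Since $\chi_{\xi_\pm}(1)=-\mu/\xi_\pm$, the identity \eqref{block} gives $\im G_{ll}(2+\mathrm i\eta)\prec\sqrt\eta$ for these $\eta$. Hence $\mathbf 1(|X-2|\le\eta)_{ll}\prec\eta^{3/2}$ for all $\eta\ge N^{-2/3}$. Define
\[
\Omega:=|X-2-\mathrm iN^{-2/3}|^{-1},\qquad \Theta:=N^{-2/3}\Omega^2+N^{-1/3}\Omega.
\]
A dyadic decomposition gives $\Theta_{ll}\prec N^{-1/3}$.

Let $Y_0,a_0,z_0$ correspond to $w_0=\mathrm iu$ with $\rho\le u\le N^{2\delta}$. By \eqref{factor},
\[
Y-Y_0=(z-z_0)(\Xi^{-1}-K/a)G(z)G(z_0)+(a_0^{-1}-a^{-1})KG(z_0).
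\]
All factors commute with $X$, and $|G(z)|+|G(z_0)|\lesssim\rho^2\Omega$. Therefore
\[
Y-Y_0=\Theta^{1/2}M\Theta^{1/2},\qquad \|M\|\lesssim\rho^Cu.
\]

Taking $u=\rho$, and using Proposition \ref{prop:Y} for $Y_0$ together with \eqref{schur}, we obtain \eqref{micro}. Taking $u=N^{2\delta}$ shows that $A_{ij}$ is the inner product of two vectors, indexed by $i$ and $j$, of squared norm $O_*(N^{-1/3+2\delta})$. Entrywise products are represented by tensor products of these vectors. Now \eqref{tracenorm} follows from $\|BB'\|_1\le\|B\|_{\rm HS}\|B'\|_{\rm HS}$.
\end{proof}

In particular, each of $Y,\wh Y,Y',A,\wh A$ has rows and columns of norm $O_*(N^{1/6})$, and Hilbert--Schmidt norm $O_*(N^{2/3})$.

\subsection{Integration by parts}

We regard $Y$ as a function of real variables $\xi_1,\dots,\xi_N$. Then $\partial_l:=\partial/\partial\xi_l$ acts by $\partial_lY=aYE_lY$.

Consider a polynomial of bounded degree, with deterministic coefficients, in the entries of $Y'$ and of $Y$ at finitely many points of $\mathbf W$. Replace its coefficients by their moduli and all entries by $N^{-1/3}$. If the result is $O_*(B)$, we say that the polynomial has \emph{order} $B$. Each derivative $\partial_l$ lowers the order by a factor $N^{-1/3}$.

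\begin{lemma}\label{lem:ibp}
If $f_1,\dots,f_N$ have order $B$, then
\[
\E\sum_l\xi_lf_l=\E\sum_l\partial_lf_l-\frac1N\E\sum_{i,l}c_{il}\,\partial_if_l+O_*(N^{1/3}B),\qquad c_{il}:=1+\kappa_2\xi_i-\xi_i\xi_l.
\]
\end{lemma}

\begin{proof}
In \eqref{switch}, $\xi_j$ increases by $1/q$ and $\xi_i$ decreases by $1/q$. By the rank-two deformation formula, the entry bound of \eqref{micro} holds along the whole segment. Taylor's formula turns the two expressions in \eqref{switch} into $N\E(\partial_j-\partial_i)f_j$ and $N\E(\partial_i-\partial_j)f_i$, with error $O_*(N\cdot N^{-2/3}B)$.

We average these with weights $1-p$ and $p$. The claim follows because $c_{il}$ equals $1/p$ if $i\in S$ and $l\notin S$, equals $1/(1-p)$ if $i\notin S$ and $l\in S$, and vanishes otherwise.
\end{proof}

We call the sum containing $c_{il}$ the \emph{cross term}.

\subsection{The variance of the diagonal entries}

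Write $Y^\circ_{ll}:=Y_{ll}-\avg Y$. The symmetry class enters through the following lemma.

\begin{lemma}\label{lem:wick}
If $\Phi$ has order $1$, then
\[
\E\Bigl[\Bigl(\sum_lY^\circ_{ll}\wh Y^\circ_{ll}-\frac2\beta\avg{Y\wh Y}\Bigr)\Phi\Bigr]=O_*(N^{1/3-\delta/2}).
\]
\end{lemma}

\begin{proof}
Since $Y'_{ij}\prec N^{-1/3-\delta/2}$, we may replace $Y,\wh Y$ by $A,\wh A$. We need two identities. First, $K\Xi Y=(Y-K)/a$ gives
\begin{equation}\label{A1}
A_{ij}=(K\Xi A)_{ij}+O_*(N^{-2/3+\delta}).
\end{equation}
Second,
\begin{equation}\label{A2}
\partial_lA=AE_lY+Y'E_lA+\text{(a matrix with entries of order $N^{-1+\delta}$)}.
\end{equation}
We also note that $\|\partial_iA\|_1=O_*(N^{1/3})$. The same statements hold for $\wh A$.

\medskip\noindent\emph{Step 1.}
By \eqref{A1},
\[
\Phi\sum_jA_{jj}\wh A_{jj}=\sum_l\xi_lf_l+O_*(N^\delta),\qquad f_l:=\Phi\,\bigl(A\diag(\wh A)K\bigr)_{ll}.
\]
Here $f_l$ has order $N^{-1/6}$, so the error in Lemma \ref{lem:ibp} is $O_*(N^{1/6})$. For each $i$, the derivative $\partial_i[\Phi A\diag(\wh A)K]$ has trace norm $O_*(N^{2\delta})$. Hence the cross term is $O_*(N^{2\delta})$.

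We turn to $\sum_l\partial_lf_l$. The term in which $\Phi$ is differentiated is $O_*(N^{-2/3}\|A\|_1)=O_*(N^{2\delta})$. The remainder in \eqref{A2} contributes $O_*(N^{1/6+\delta})$. What is left is $\Phi$ times the sum of four terms, which we evaluate using Lemma \ref{lem:micro}:
\begin{align*}
\sum_{j,l}\wh A_{jj}(K\circ Y^\top)_{jl}A_{ll}&=N\avg A\avg{\wh A}+O_*(1),\\
\tr\bigl(K\diag(Y')A\diag(\wh A)\bigr)&=O_*(N^{2\delta}),\\
\sum_{j,l}(K\circ\wh Y^\top)_{jl}(A^\top\circ\wh A)_{jl}&=\avg{A\wh A}+O_*(N^{4\delta}),\\
\sum_{j,l}(K\circ Y')_{jl}(A\circ\wh A)_{lj}&=\theta\avg{A\wh A^\top}+O_*(N^{4\delta}).
\end{align*}
Thus
\begin{equation}\label{step1}
\E\Bigl[\Bigl(\sum_lA^\circ_{ll}\wh A^\circ_{ll}-\avg{A\wh A}-\theta\avg{A\wh A^\top}\Bigr)\Phi\Bigr]=O_*(N^{1/6+\delta}).
\end{equation}
If $\beta=1$, then $\wh A^\top=\wh A$ and $\theta=1$, and the proof is complete.

\medskip\noindent\emph{Step 2.}
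Let $\beta=2$. By \eqref{A1},
\[
\Phi\tr A\wh A^\top=\sum_l\xi_lf_l+O_*(N^{1+\delta}),\qquad f_l:=\Phi\,(A\wh A^\top K)_{ll}.
\]
Now $f_l$ has order $N^{5/6}$. The error in Lemma \ref{lem:ibp} and the remainder in \eqref{A2} contribute $O_*(N^{7/6+\delta})$. The derivative $\partial_i[\Phi A\wh A^\top K]$ has trace norm $O_*(N)$, which bounds the cross term. The term of $\sum_l\partial_lf_l$ in which $\Phi$ is differentiated is also $O_*(N)$. The remaining terms are $\Phi$ times
\begin{align*}
\tr\bigl(\diag(A)Y\wh A^\top K\bigr)+\tr\bigl(\diag(Y')A\wh A^\top K\bigr)&=O_*(N),\\
\sum_l(\wh A^\top K)_{ll}(A\wh Y^\top)_{ll}&=O_*(N^{1/3}\|\wh A\|_1)=O_*(N^{1+2\delta}),\\
\sum_{j,l}(K\circ Y')_{jl}(A\wh A^\top)_{ll}&=\theta\tr A\wh A^\top+O_*(N).
\end{align*}
Hence $(1-\theta)\E[\avg{A\wh A^\top}\Phi]=O_*(N^{1/6+\delta})$. Since $1-\theta\ge c_0$, the claim follows from \eqref{step1}.
\end{proof}

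\subsection{Proof of Proposition \ref{prop:loop}}

We first express the relevant traces in terms of
\[
\wt s(w):=\frac{1-a-\mu\avg Y}\alpha,
\]
which is a polynomial of order $1$. Recall that $N\alpha^3=\mu^2$.

By \eqref{trace} we have $\avg{\Xi Y}=O_*(N^{-2/3})$. Hence $k^{-1}\tr QY=\avg Y+O_*(N^{-2/3})$. Also, $p/\chi_{\xi_+}$ has derivative $-\mu^{-2}$ at $a=1$, and $p(\xi_++\xi_+^{-1})/\chi_{\xi_+}(1)=-1/\mu$. Summing \eqref{block} over $S$ therefore gives
\begin{equation}\label{stilde}
s=\wt s+O_*(N^{-1/3}).
\end{equation}

Next, \eqref{trace} and $(1-a)^2=a\alpha^2w$ give
\begin{equation}\label{quad}
N\avg{\Xi Y}-N\avg Y^2=-\frac{\wt s^{\,2}-w}\alpha+O_*(1).
\end{equation}

By \eqref{ascale}, \eqref{micro}, and Cauchy's estimate, derivatives and difference quotients of $Y_{ll}$ in $a$ are $O_*(1)$. Hence \eqref{ward} with $D=\Xi$ reads
\[
(1-a\wh a)(Y\wh Y)_{ll}=1+\mu\frac{Y_{ll}-\wh Y_{ll}}{a-\wh a}+O_*(N^{-1/3}).
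\]
Using $(a-\wh a)(1-a\wh a)=-a\wh a\,\alpha^2(w-\wh w)$, we deduce
\begin{equation}\label{two}
\avg{Y\wh Y}=\frac{\wt s(w)-\wt s(\wh w)}{\alpha(w-\wh w)}+O_*(1),\qquad (Y^2)_{ll}=\frac1{1-a^2}-\frac\mu{\alpha^2}\partial_wY_{ll}+O_*(1).
\end{equation}
Since $\partial_l\wt s=-\mu a(Y^2)_{ll}/(N\alpha)$, the second identity yields
\begin{equation}\label{ds}
\partial_l\wt s=\partial_wY_{ll}+\text{(a term independent of $l$)}+O_*(N^{-2/3}).
\end{equation}

Now let $Y$ correspond to $w_1$ and let $\Phi:=\prod_{j=2}^n\wt s(w_j)$. We apply Lemma \ref{lem:ibp} to $f_l=Y_{ll}\Phi$, which has order $N^{-1/3}$. The cross term equals
\[
a\Phi\bigl(\avg{Y^2}+\kappa_2\avg{Y\Xi Y}-\avg{\Xi Y\Xi Y}\bigr)+\avg Y\sum_i\partial_i\Phi+\bigl(\kappa_2\avg Y-\avg{\Xi Y}\bigr)\sum_i\xi_i\partial_i\Phi.
\]
Since $Y\Xi Y=\partial_aY$ has entries $O_*(1)$, we have $\sum_i\xi_i\partial_i\Phi=O_*(N^{1/3})$. So the cross term is $\Phi\avg{Y^2}+\avg Y\sum_i\partial_i\Phi+O_*(1)$. We obtain
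\[
\E\bigl[(N\avg{\Xi Y}-N\avg Y^2)\Phi\bigr]=\E\Bigl[\Bigl(\sum_l(Y^\circ_{ll})^2-\avg{Y^2}\Bigr)\Phi\Bigr]+\E\sum_lY^\circ_{ll}\,\partial_l\Phi+O_*(1).
\]

We use \eqref{quad} on the left. By Lemma \ref{lem:wick} and \eqref{two}, the first term on the right is
\[
\frac1\alpha\Bigl(\frac2\beta-1\Bigr)\E[\wt s\,'(w_1)\Phi]+O_*(N^{1/3-\delta/2}).
\]
In the second term we insert \eqref{ds}. The part independent of $l$ drops out, because $\sum_lY^\circ_{ll}=0$. We then apply Lemma \ref{lem:wick} and \eqref{two}, differentiated in $\wh w$ at $\wh w=w_j$ with the test function held fixed. The result is
\[
\frac2{\beta\alpha}\sum_{j=2}^n\E\Bigl[\partial_{w_j}\frac{\wt s(w_1)-\wt s(w_j)}{w_1-w_j}\prod_{i\ne1,j}\wt s(w_i)\Bigr]+O_*(N^{1/3-\delta/2}).
\]
Multiplying by $\alpha$ and using \eqref{stilde} proves the proposition. \qed

\subsection{Conclusion of the proof}

For each $n$ we may choose $\delta_1$ so small that $\mathcal L_n=O(N^{-\delta/4})$ on $\mathbf W$. By Theorem \ref{thm:BH}, the points $x_j$ converge vaguely in distribution to the $\mathrm{Airy}_\beta$ process. It remains to show that no point $x_j$ with $j>d$ escapes to $+\infty$. We use a choice of test function from \cite{BMP}.

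Fix a small $\delta_1$. Let $w=x+\mathrm i$ with $1\le x\le\rho/2$, and put $\mathcal P:=s(w)^2-w$. The polynomial $\mathcal P\,\overline{\mathcal P}^2$ has degree six in $s(w)$ and $s(\bar w)$, with coefficients $O(\rho^3)$. We take the corresponding linear combination of the estimates on $\mathcal L_1,\dots,\mathcal L_7$, with $w_1=w$. Since $\im w=1$, both $s'(w)$ and the differentiated difference quotients are bounded in modulus by $\im s(w)$. For small enough $\delta_1$ we get
\[
\E|\mathcal P|^4\lesssim\E\bigl[\im s\,|\mathcal P|^3+|s|\im s\,|\mathcal P|^2\bigr]+1.
\]
One of the numbers $|s\pm\sqrt w|$ is at least $\sqrt x$, so the other is at most $|\mathcal P|/\sqrt x$. Therefore
\[
\im s\le\frac{1+|\mathcal P|}{\sqrt x},\qquad |s|\le2\sqrt x+\frac{|\mathcal P|}{\sqrt x}.
\]
It follows that $\E|\mathcal P|^4\lesssim x^{-1/2}\,\E|\mathcal P|^4+\E|\mathcal P|^3+1$. Hence $\E|\mathcal P|^4\lesssim1$ once $x$ exceeds a large constant.

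If some $x_j$ lies in $[x-1,x+1]$, then $\im s\ge1/2$, and so $|\mathcal P|\ge\sqrt x/2-1$. This has probability $O(x^{-2})$. Summing over integers $x$, we find that $[R,\rho/2]$ contains a point with probability $O(1/R)$. By Theorem \ref{thm:edge}(i), with overwhelming probability the only points above $\rho/2$ are the $d$ points coming from the eigenvalue $1$. Thus
\[
\limsup_{N\to\infty}\mathbb P(x_{d+1}\ge R)\lesssim1/R.
\]
Together with vague convergence, this proves Theorem \ref{thm:edge}(ii). \qed

\end{document}
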